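\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\D}[1]{\widehat{#1}}
\newcommand{\LG}{{}^{L}G}
\newcommand{\lG}{\widetilde{G}}
\newcommand{\lE}{\widetilde{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
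\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the existence of supercuspidal L-packets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50 (primary); 11S37, 14D24 (secondary)}
\keywords{local Langlands correspondence, L-packets, base change, Fargues--Fontaine curve}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field $F$. We prove that every supercuspidal Langlands parameter of $G$ is the Fargues--Scholze parameter of a supercuspidal representation of $G(F)$. There is no restriction on $p$ or on $G$. In particular, the Fargues--Scholze correspondence is surjective for quasisplit groups. When the derived group is simply connected, we show that the packet is in bijection with the irreducible projective representations, for one multiplier, of the full component group of the parameter. The proof is local. Its main step is a geometric form of cyclic base change which allows wild ramification.
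\end{abstract}

\maketitle

\section{Some standard notations}

We write $F$ for a finite extension of $\Q_p$ and $W_F$ for its Weil group. We fix $\ell\neq p$, put $k=\overline{\Q}_\ell$, and identify $k$ with $\mathbb{C}$. For a connected reductive group $G$ over $F$, let $\Omega$ be its absolute Weyl group and $F_0$ the splitting field of its quasisplit inner form. Put $\Gamma=\Gal(F_0/F)$ and $\LG=\D{G}\rtimes\Gamma$. A \emph{parameter} is a continuous semisimple homomorphism $\phi:W_F\to\LG$ over $\Gamma$, taken up to $\D{G}$-conjugacy. Its centralizer in $\D{G}$ is $S_\phi$, and $\cS_\phi=S_\phi/S_\phi^0Z(\D{G})^\Gamma$. We call $\phi$ \emph{supercuspidal} if $S_\phi^0\subseteq Z(\D{G})$. Its restriction to $W_E$ is denoted by $\phi_E$. All functors between categories of sheaves are derived, and $D(k)$ is the derived category of $k$-vector spaces.

\section{Introduction}

The local Langlands conjecture divides the irreducible smooth representations of $G(F)$ into packets indexed by parameters. In \cite{Xu}, Xu studies how the packets of $G$ determine those of a larger group $\lG$ with the same derived group. His starting hypothesis is that the packets of $G$ exist and are governed by the groups $\cS_\phi$. Since then, Fargues and Scholze \cite{FS} have attached a parameter $\phi_\pi$ to every irreducible representation $\pi$, for every $G$. So there is a candidate packet
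\[
\Pi_\phi(G)=\{\pi:\phi_\pi=\phi\}.
\]
If $\phi$ is supercuspidal, its members are supercuspidal and it should be the true L-packet. One then expects the following.

\begin{itemize}
\item \textbf{Existence.} The set $\Pi_\phi(G)$ is not empty.
\item \textbf{Size.} If $G$ is quasisplit, $\Pi_\phi(G)$ is indexed by the irreducible representations of $\cS_\phi$ (see \cite[Conjecture 2.1]{Xu}).
\item \textbf{Restriction.} If $\tilde\phi$ is a lift of $\phi$ to $\lG$, the members of $\Pi_{\tilde\phi}(\lG)$ restrict to those of $\Pi_\phi(G)$.
\end{itemize}

The third property follows from known compatibilities of the construction (see Section~\ref{sec:lifting}). The construction does not address the first two, since it goes from representations to parameters. We prove the first in general.

\begin{theorem}\label{thm:existence}
Let $G$ be a connected reductive group over $F$.
\begin{enumerate}
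\item If $\phi$ is supercuspidal, then $\Pi_\phi(G)\neq\emptyset$.
\item If $G$ is quasisplit, then $\Pi_\phi(G)\neq\emptyset$ for every parameter $\phi$.
\end{enumerate}
\end{theorem}

We prove the second up to a $2$-cocycle. Recall that the basic classes $b\in B(G)$ correspond to the characters $\kappa(b)$ of $Z(\D{G})^\Gamma$, and that each defines an inner form $G_b$.

\begin{theorem}\label{thm:size}
Suppose $G$ is quasisplit with simply connected derived group, and $\phi$ is supercuspidal. There is a class $c_\phi\in H^2(\cS_\phi,k^\times)$, and a bijection $\rho\mapsto\pi_\rho$ from the irreducible algebraic $c_\phi$-projective representations of $S_\phi$ onto $\bigsqcup_{b\ \mathrm{basic}}\Pi_\phi(G_b)$, with the following properties.
\begin{enumerate}
\item The representation $\pi_\rho$ belongs to $G_b$ if and only if $Z(\D{G})^\Gamma$ acts on $\rho$ by $\kappa(b)$.
\item For $V\in\Rep(\LG)$, the Hecke operator $T_V$ satisfies
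\[
T_V\pi_\rho\cong\bigoplus_{\rho'}\pi_{\rho'}\boxtimes\Hom_{S_\phi}(\rho',V\otimes\rho),
\]
where $W_F$ acts on $V$ through $\phi$.
\end{enumerate}
In particular $\Pi_\phi(G)$ is finite, and $\sum_{\pi_\rho\in\Pi_\phi(G)}(\dim\rho)^2=|\cS_\phi|$. If $\cS_\phi=1$, there is exactly one representation of $G(F)$ with parameter $\phi$.
\end{theorem}

The class $c_\phi$ is expected to be trivial. We do not prove this, and we do not prove the endoscopic character identities.

For $GL_n$ and its inner forms, and for many classical groups, such results follow by comparison with correspondences constructed by global methods; see \cite{FS}, \cite{HKW}, \cite{DvHKZ}. For general groups the closest result is due to Cotner and Feng \cite{CF}. Assuming that $G$ is tame and $p\nmid|\Omega|$, they show that the fibres are finite and that every supercuspidal parameter is attained after restriction to inertia. Over function fields, Beuzart-Plessis, Harris and Thorne \cite{BPHT} prove existence for unramified semisimple groups when $p\nmid|\Omega|$, assuming a stable twisted trace formula. The program of Hansen and Mann \cite{HM} takes a classical correspondence as input. The theorems above include, for example, all supercuspidal parameters of $E_8$ over $\Q_2$.

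Our strategy is to simplify $\phi$ by a chain of cyclic extensions, as in \cite{Hen}, \cite{Sch13} and \cite{BPHT}. For this we need to control the Fargues--Scholze parameters under base change along a cyclic extension $E/F$, which may be wildly ramified. The key observation is that the Fargues--Fontaine curve of $E$ is an \'etale cover of that of $F$ in which every closed point splits. So the stacks that compute twisted traces for $E$ and ordinary traces for $F$ have the same local structure. They are fibred over the same Hitchin base, and they differ by a torsor under a Picard group. This torsor has finite order, and the Picard group acts unipotently on the stable part of the cohomology. Hence the stable parts agree.

Several ideas used here come from elsewhere. The comparison is modelled on Kottwitz's proof of the base change fundamental lemma \cite{Kot86}, and the Picard action is Ng\^o's \cite{Ngo}. Its unipotence is an analogue of a theorem of Yun \cite{Yun}. The formalism of traces is that of \cite{GKRV}. In Section~\ref{sec:Levi} we use a commutator relation for Chern classes on the Hecke stack. Relations of this kind occur for algebraic curves in \cite{LW}, \cite{Wang}, and are related to \cite{Ber}. The result of that section has precedents in \cite{Ham}; see also \cite{Cas}.

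In Section~\ref{sec:traces} we state the categorical form of our result and the base change theorem. The latter is proved in Section~\ref{sec:BC}. Section~\ref{sec:Levi} treats parameters that come from a proper Levi subgroup. We carry out the induction in Section~\ref{sec:proofs}, and return to the lifting problem in Section~\ref{sec:lifting}.

\section{Hecke operators and their traces}\label{sec:traces}

\subsection{Sheaves on $\Bun_G$}

As in \cite{HHS}, $D(Y)$ denotes the category of motivic sheaves of \cite{SchB}, \cite{SchM} on a small v-stack $Y$, with coefficients changed to $k$ by the \'etale realization over $\overline{\mathbb{F}}_p$. This is a six-functor formalism with v-descent. Pullback to geometric points is conservative, pullback to an open perfectoid disc is fully faithful, and the category of a geometric point is compactly generated. On $\Bun_G$ one recovers the category and the Hecke operators of \cite{FS}.

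Let $X_S$ be the Fargues--Fontaine curve over an affinoid perfectoid space $S$, and let $\Div=\Div_F$ be the space of its degree one divisors. It is proper and cohomologically smooth, its local systems are Weil--Deligne representations, and $R\Gamma(\Div,k)=k\oplus k[-1]$. We use the following facts from \cite{FS}, \cite{SchM}.

\begin{enumerate}
\item[(F1)] The category $\cC=D(\Bun_G)$ is compactly generated and is glued from the categories $D(G_b(F))$, $b\in B(G)$. Each $V\in\Rep(\LG^I)$ gives a Satake sheaf $\IC_V$ on the Hecke stack over $\Div^I$, and a functor $T_V$ whose values are ind-local systems along $\Div^I$. These functors preserve compact objects and objects with admissible stalks. They extend to an action of $\QCoh(\Par_G)$, where $\Par_G$ is the stack of Langlands parameters \cite[IX.2, X.1]{FS}.

\item[(F2)] The map $\pi\mapsto\phi_\pi$ is compatible with parabolic induction, central characters, twists by characters, and homomorphisms inducing isomorphisms of adjoint groups. The parameter of the sheaf $i_{b!}\pi$ is the composite of $\phi_\pi$ with ${}^LG_b\to\LG$. Here we absorb the usual modulus character and shift into $i_{b!}$ \cite[IX.6, IX.7]{FS}.

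\item[(F3)] Let $G$ be quasisplit, $P$ a standard parabolic subgroup with Levi factor $M$, and $b\in B(M)$ basic. Suppose the Newton point of $b$ is far enough inside the chamber of $P$, in terms of $V$. Then the stalks of $T_Vi_{b!}\pi$ are those of the Hecke operator of $M$ for $V|_{{}^LM}$ applied to $\pi$. This is compatible with composition of Hecke operators and with the Weil group actions.
\end{enumerate}

Fact (F3) is the proof of \cite[Theorem IX.7.2]{FS}: a bounded modification inherits a reduction to $P$, this reduction is still part of the Harder--Narasimhan reduction, and integrating $\IC_V$ over semi-infinite orbits gives restriction to ${}^LM$.

We call an object of $\cC$ \emph{finite} if it is compact and its stalks have finite length. Morphism complexes between finite objects have finite total dimension.

\subsection{The fibre at a parameter}\label{subsec:fibre}

For a parameter $\phi$ put
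\[
\cC_\phi=\cC\otimes_{\QCoh(\Par_G)}D(k).
\]
This is the category of Hecke eigensheaves with eigenvalue $\phi$. Twisting by unramified characters of $G$ shows that it does not change under unramified central twists of $\phi$.

We call $\phi$ \emph{regular} if it has finite image and $A=S_\phi^0$ is a torus. In that case let $\fa$ be the Lie algebra of $A$, and let $R$ be its completed local ring at $1$. The formal neighbourhood of $\phi$ in $\Par_G$ is $[A^\wedge/S_\phi]$, with universal parameter $w\mapsto\phi(w)t^{\deg w}$. Let $\cC^\wedge\subseteq\cC$ be the subcategory of objects supported at $\phi$. It is generated by the objects $i_{b!}\pi$ with $\pi$ irreducible and parameter $\phi$. Every $\rho\in\Rep(S_\phi)$ acts on it by a functor $T_\rho$. Let $\cC'$ be the category of modules in $\cC^\wedge$ over the separable algebra $\cO(\pi_0S_\phi)$. It is linear over $\QCoh([A^\wedge/A])$, so each $\mu\in X^*(A)$ gives an autoequivalence $\cL_\mu$ of $\cC'$.

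\begin{theorem}\label{thm:fibre}
Suppose $G$ is quasisplit with simply connected derived group, and $\phi$ is regular. Then $\cC_\phi\simeq D(k)$.
\end{theorem}

\begin{lemma}\label{lem:cuspidal}
Suppose $\phi$ is supercuspidal with finite image. Then $\cC_\phi\simeq\prod_\Sigma D(k)$ for a set $\Sigma$, possibly empty. If $\Sigma$ is a point, then $\cC'$ is an orthogonal sum of copies of the category of torsion complexes over $R$. They are generated by simple objects $B_\mu$, $\mu\in X^*(A)$, such that $\cL_{\mu'}B_\mu\cong B_{\mu+\mu'}$ and $B_\mu$ lies on basic strata with $\kappa(b)|_A=\mu$.
\end{lemma}

\begin{proof}
By (F2), the irreducible objects with parameter $\phi$ are supercuspidal representations on basic strata. Deforming such a representation amounts to deforming its central character. So $\cC^\wedge$ is an orthogonal sum of copies of the category of torsion complexes over $R$, and $\cC^\wedge\otimes_Rk$ is a product of copies of $D(k)$. The same remains true for modules over $\cO(\pi_0S_\phi)$, since this algebra is separable and the endomorphism algebras of the free modules on simple objects are finite dimensional. The functor $\cL_\mu$ shifts $\kappa(b)|_A$ by $\mu$. Therefore $\cC_\phi$ is the part of $\cC'\otimes_Rk$ on which $\kappa(b)|_A$ is trivial.
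\end{proof}

\subsection{Twisted traces}\label{subsec:traces}

Let $E/F$ be cyclic of degree $n$ with generator $\sigma$. The curve of $E$ is $X_S\times_FE$, and $\sigma$ acts on $\cC_E=D(\Bun_{G_E})$. Let $\cI^\sigma_I\to\Div_E^I$ classify a $G$-bundle $\cE'$ on $X_S\times_FE$ together with an isomorphism $\alpha':\sigma^*\cE'\to\cE'$ away from the legs, meromorphic along them. For $V\in\Rep(\LG^I)$ let
\[
\HH_I^\sigma(V)\in D(\Div_E^I)
\]
be the pushforward with compact supports of $\IC_V$. When $E=F$ we drop $\sigma$ and the primes.

The complex $\HH^\sigma_I(V)$ is the integral over the diagonal of the kernel of $\sigma T_V$. So it is the categorical trace of $\sigma T_V$ on $\cC_E$, and in particular it is a complex of ind-local systems. Writing $\alpha'$ as a chain of modifications, one can move the $i$-th modification from one end of the chain to the other. This gives the partial Frobenius isomorphism $\Phi_i$, which covers the action of $\sigma$ on the $i$-th leg. Put $s_i=\Phi_i^n$. In this way the cohomology of $\HH^\sigma_I(V)$ is a representation of $\widetilde{W}^I$, where
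\[
\widetilde{W}=W_F\times_{\Gal(E/F)}\Z .
\]
We let $s$ be the central element $(1,n)$ of $\widetilde W$.

The derived fixed point stack $\Par_{G_E}^\sigma$ is the stack of parameters of $\widetilde{W}$. We recall the formalism of enhanced traces \cite[\S\S3--4]{GKRV}, which applies to any $\sigma$-equivariant dualizable module category. There is an object $\mathcal{F}^\sigma\in\QCoh(\Par^\sigma_{G_E})$ such that
\begin{equation}\label{eq:trace}
\HH^\sigma_I(V)=R\Gamma(\Par^\sigma_{G_E},\mathcal{F}^\sigma\otimes V),
\end{equation}
compatibly with fusion and with $\widetilde{W}^I$. Its formation commutes with equivariant base change. Hence its fibre at a point over $\phi_E$ is the trace of the induced automorphism of $\cC_{E,\phi_E}$.

We define $\Phi_i$ geometrically, without the sign in the commutativity constraint of the Satake category. This changes $\Phi_i$ by the parity of the $i$-th modification. The change is undone by conjugating with the parity function on $\pi_0\Bun_{G_E}$, so \eqref{eq:trace} is unaffected.

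For $V\in\Rep(\LG)$, let $\sh_V$ be the following operator: create $V\otimes V^*$ at an auxiliary leg, apply $s$ to the factor $V$, and annihilate. Under \eqref{eq:trace} it is multiplication by $\tr(s|V)$. Choose irreducible $V_1,\dots,V_e$, with $e\geq1$, whose characters generate the algebra spanned by the restrictions to $\D{G}$ of the characters of $\LG$. Put $h_j=\sh_{V_j}-\dim V_j$. The \emph{stable part} $\HH^\sigma_I(V)_\st$ is the local cohomology with respect to $(h_1,\dots,h_e)$.

The stable part is supported where $s$ is unipotent. There $s^{1/n}$ is defined, and $w\mapsto(w,j)s^{-j/n}$ is a parameter of $W_F$. This identifies the completion of $\Par^\sigma_{G_E}$ along that locus with the corresponding completion for $E=F$. In particular $W_F^I$ acts on the cohomology of $\HH^\sigma_I(V)_\st$.

Put $N=|\Omega|\,[F_0:F]$. We say $E/F$ is \emph{liftable} if it lies in a cyclic extension $\lE/F$ of degree $m=nN$.

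\begin{theorem}[Base change]\label{thm:BC}
Suppose $G$ is quasisplit with simply connected derived group, and $E/F$ is liftable. There are $W_F^I$-equivariant isomorphisms
\[
H^i\big(\HH_I(V)_\st\big)\cong H^i\big(\HH^\sigma_I(V)_\st\big),
\]
natural in $V$, compatible with fusion, and commuting with the $h_j$.
\end{theorem}

\begin{corollary}\label{cor:descent}
Under the same assumptions, let $\phi$ be a supercuspidal parameter with finite image. If $\cC_{E,\phi_E}\simeq D(k)$, then $\cC_\phi\simeq D(k)$.
\end{corollary}

\begin{proof}
Take one leg. The isomorphisms of the theorem commute with the excursion operators of $W_F$, since these are built from fusion and the Weil group actions. The unramified twists of $\phi$ form a connected component of $\Par_G$, which is a gerbe over a quotient of the central torus $A$. The cohomology modules in question have countable dimension, and $k$ is uncountable. So they are all flat at a very general point of this component. We replace $\phi$ by such a twist, which changes neither fibre category. Then the derived fibres at $\phi$ of $\HH(V)_\st$ and $\HH^\sigma(V)_\st$ have isomorphic cohomology, compatibly with the $h_j$.

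Let $r=\dim A$. Near $(\phi,s=1)$, the fibre of either fixed point stack over $\phi$ is $A^\wedge\times\operatorname{Spec}\operatorname{Sym}(\fa^*[1])$. So either derived fibre has the form $(\mathcal{G}\otimes V)^{S_\phi}$, where $\mathcal{G}$ is a torsion complex on this space. The fibre of $\mathcal{G}$ at the origin is $Q=k^{\oplus\Sigma}$ in the untwisted case, by Lemma~\ref{lem:cuspidal}. In the twisted case it is the trace $Q^\sigma$ of an automorphism of finite order of $D(k)$, which is a line in degree $0$.

A torsion complex over $R$ with fibre $Q$ in degree $0$ is the tensor product of $Q$ with the injective hull of $k$, placed in degree $r$. The exterior algebra contributes only in lower degrees. The $h_j$ generate the maximal ideal of $R$. Taking the part of $H^r$ killed by them, we obtain
\[
\dim(Q\otimes V)^{S_\phi}=\dim(Q^\sigma\otimes V)^{S_\phi}\qquad(V\in\Rep(\LG)).
\]
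The group $A$ acts trivially on $Q$ and $Q^\sigma$. Indeed, a Hecke operator on which $A$ acts by a nontrivial character moves every component of the stack of bundles, and so has trace zero. Apply the equality to the tensor powers of a faithful representation $V$ of $\LG/A$ containing the trivial one. It shows first that $Q$ is finite dimensional. Dividing by $(\dim V)^j$ and letting the exponent $j$ tend to infinity gives $\dim Q=\dim Q^\sigma=1$.
\end{proof}

\section{Base change}\label{sec:BC}

In this section we prove Theorem~\ref{thm:BC}. We extend $\sigma$ to a generator of $\Gal(\lE/F)$.

\subsection{The Hitchin fibration}

We add $e$ auxiliary legs, one for each $h_j$, and lift all legs to $\Div_{\lE}$. We work over the open subset $Y$ defined by two conditions: legs in $I$ with the same image in $\Div_F$ are equal, and the image of each auxiliary leg differs from the images of all other legs. Over $S\to Y$ the legs give a divisor $D\subset X_S$, together with a section of $X_S\times_F\lE$ over the completion along $D$. We call this section the \emph{first sheet}. Put $U=X_S\setminus D$, and let $\BB$ be the punctured completion along $D$. A \emph{lattice} in a bundle over $\BB$ is an extension to the completion.

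By Beauville--Laszlo gluing, a point of $\cI$ is a $G$-bundle $\cE$ on $U$, an automorphism $\alpha$ of it, and a lattice $L$ in $\cE|_\BB$. The lattice is required to be $\alpha$-stable at the auxiliary legs. Similarly, a point of $\cI^\sigma$ is a $G$-bundle $\cE'$ on $U\times_FE$, a $\sigma$-semilinear automorphism $\alpha'$, and a lattice $L$ on the first sheet. The lattices on the other sheets are $\alpha'L,\dots,\alpha'^{\,n-1}L$. In the second case put $\alpha=\alpha'^{\,n}$. In both cases $\IC_V$ is pulled back through the relative position of $L$ and $\alpha L$. Where the legs have distinct images, $\Phi_i$ replaces $L$ by $\alpha'L$ on the next sheet at the $i$-th leg, and $s_i$ replaces $L$ by $\alpha L$ there.

Let $T$ be the universal Cartan of $G$ and $\fc=T/\Omega$. The invariants of $\alpha$ define a point $a\in\fc(U)$. In the twisted case this holds because $\alpha$ commutes with $\alpha'$. Let $\cB\to Y$ be the space of such $a$. If we bound the poles in terms of $V$, it is closed in a Banach--Colmez space. We obtain maps $f:\cI\to\cB$ and $f^\sigma:\cI^\sigma\to\cB$, and we put
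\[
\cK=f_!\IC_V,\qquad\cK^\sigma=f^\sigma_!\IC_V .
\]
The operator $h_j$ is defined by the correspondence of pairs of lattices at the $j$-th auxiliary leg, and this correspondence lies over $\cB$. Since these legs are disjoint, the polynomial ring in the $h_j$ acts on $\cK$ and on $\cK^\sigma$. Let $\cK_\st$ and $\cK^\sigma_\st$ be the local cohomology objects. Their pushforwards with compact supports to $Y$ are the stable parts of Section~\ref{subsec:traces}.

We will construct isomorphisms between these stacks by changing the bundle on $U$ while keeping $(\cE,\alpha)|_\BB$ unchanged. Any such isomorphism respects the sheaves $\IC_V$, the morphisms between them, fusion, and the $h_j$. The reason is that all of these are defined in terms of lattices over $\BB$.

\subsection{The Picard group and its torsor}

The map $T_{F_0}\to\fc$ is finite flat of degree $N$, since the derived group is simply connected. Let $J$ be the Weil restriction of the constant group scheme $T$ along this map. It is a Weil restriction of a split torus, and it has a tautological section $\tau$.

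For $g\in G$ with invariants $a$, there is a homomorphism
\[
\iota:J_a\to Z_G(g),\qquad\iota(\tau)=g^N,
\]
which is algebraic in $g$ and equivariant under conjugation. For regular semisimple $g$ it is the product over the Borel subgroups containing $g$ and the embeddings of $F_0$. In general, the norm maps $J$ to the fibrewise identity component of the $\Omega$-invariants in the Weil restriction of $T$ along $T\to\fc$. That group is open in the regular centralizer, and the regular centralizer maps to every centralizer; see \cite[\S\S2.1, 2.4]{Ngo}, and \cite{Chi} for the group case.

For $S\to\cB$, let $\cP(S)$ be the group of $J_a$-torsors on $U$ with a trivialization over $\BB$. These objects have no automorphisms. Twisting $\cE$ through $\iota$ defines an action of $\cP(S)$ on $\cI_S$, and hence on $\cK_\st|_S$.

Let $\cP^\sigma(S)$ be the set of triples $(\cT,\theta,\varepsilon)$. Here $\cT$ is a $J_a$-torsor on $U\times_F\lE$, the map $\theta:\sigma^*\cT\to\cT$ is an isomorphism with $\theta^m=\tau$, and $\varepsilon$ is a trivialization of $\cT$ over $\BB$ on the first sheet. If this set is not empty, it is a torsor under $\cP(S)$.

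\begin{lemma}\label{lem:twist}
Each $\cT\in\cP^\sigma(S)$ defines an isomorphism $\Psi_\cT:\cI_S\to\cI^\sigma_S$, compatibly with the action of $\cP(S)$. Moreover, there is a natural map $\Nm:\cP^\sigma(S)\to\cP(S)$ with $\Nm(g\cT)=g^m\Nm(\cT)$ for $g\in\cP(S)$.
\end{lemma}

\begin{proof}
Pull $(\cE,\alpha)$ back to $U\times_F\lE$ and twist it by $\cT$. The result carries $\alpha$ and a commuting semilinear automorphism $\theta$, with $\theta^{nN}=\alpha^N$. So $\theta^n\alpha^{-1}$ is a descent datum for $\lE/E$. On the descended bundle $\cE'$, the map $\theta$ induces $\alpha'$ with $\alpha'^{\,n}=\alpha$. The trivialization $\varepsilon$ identifies $(\cE',\alpha)$ on the first sheet with $(\cE,\alpha)|_\BB$, and we use it to transport the lattice.

For the inverse, pull $(\cE',\alpha')$ back to $\lE$ and twist it by $\cT^{-1}$. The resulting semilinear automorphism has $m$-th power $\alpha^N\iota(\tau)^{-1}=1$. So it is a descent datum to $F$.

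Finally, $\Nm(\cT)$ is the norm of $\cT$ from $U\times_F\lE$ to $U$, trivialized over $\BB$ by the product of $\varepsilon,\theta\varepsilon,\dots,\theta^{m-1}\varepsilon$.
\end{proof}

\subsection{Local sections of the torsor}

We need a weak form of Tsen's theorem for the curve; compare \cite{Far}. For an algebraically closed perfectoid field $C$, let $K_C$ be the function field of $X_C$.

\begin{lemma}\label{lem:Tsen}
Let $\mathcal{D}$ be a central simple algebra over a finite extension $K'$ of $K_C$. There is an extension $C'$ of $C$ such that $\mathcal{D}\otimes_{K_C}K_{C'}$ is split.
\end{lemma}

\begin{proof}
Enlarge $C$ so that the number of factors of $K'$ is maximal and the indices are minimal. If the lemma fails, we may assume that $\mathcal{D}$ is a division algebra of index $d>1$ and remains one after every enlargement of $C$. This is preserved if we replace $F$ by its unramified extension of a large prime degree. So we may also assume that $\mu_l\subset F$ for a prime $l\nmid pd$.

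Choose vector bundles $\mathcal{V}$ and $\mathcal{V}'$ with generic fibres $\mathcal{D}$ and $K'$, such that the reduced norm maps $\mathcal{V}$ to $\mathcal{V}'$. It induces a map of Banach--Colmez spaces
\[
\BC(\mathcal{V}(j))\to\BC(\mathcal{V}'(dj)),
\]
homogeneous of degree $d$. For large $j$, both are acyclic and cohomologically smooth \cite[II.2, II.3]{FS}. Their dimensions are $u=d^2[K':K_C]j+O(1)$ and $u'=d[K':K_C]j+O(1)$, so $u>u'$.

Since $\mathcal{D}$ is a division algebra, the map restricts to the complements of the origins. By purity these have the $\mathbb{F}_l$-cohomology of spheres of dimensions $2u-1$ and $2u'-1$. The group $\mu_l$ acts freely on both, and the map is equivariant up to an automorphism of $\mu_l$. The quotient of the target has finite cohomological dimension. By the Gysin sequence, $H^{2u'}(B\mu_l,\mathbb{F}_l)$ therefore vanishes on it. But this group injects into the cohomology of the quotient of the source, because $2u'\leq 2u-2$. This is a contradiction.
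\end{proof}

\begin{proposition}\label{prop:sections}
Every $S\to\cB$ has a v-cover by affinoids $S'$ with $\cP^\sigma(S')\neq\emptyset$.
\end{proposition}

\begin{proof}
Let $\widetilde{U}\to U$ be the pullback of $T_{F_0}\to\fc$, and extend it to a finite flat cover of $X_S$. We treat the coordinates of the split torus separately. So $\tau$ is a unit on $\widetilde{U}$, and $\cT$ is to be a line bundle on $\widetilde{U}\times_F\lE$.

Fix a geometric point of $S$. Apply Lemma~\ref{lem:Tsen} to the cyclic algebras $(\lE/F,\tau)$ at the generic points of $\widetilde{U}$. After enlarging the point, we find a rational function $\beta$ on $\widetilde{U}\times_F\lE$ with norm $\tau$. Nilpotents cause no difficulty, since unipotent elements have $m$-th roots. Write $\beta$ as a quotient of two sections of vector bundles of positive slopes defined over $S$. Such pairs of sections are parametrized by a cohomologically smooth $S$-space $S_1$, and $S_1\to S$ is universally open. So it suffices to find a section of $\cP^\sigma$ \'etale locally near the given point of $S_1$.

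At that point, $\beta$ is a unit outside a finite subset $Z$ of the curve containing $D$. The residue fields of $Z$ are algebraically closed. Hence the cover defined by $\lE$ splits over an analytic neighbourhood $V_1$ of $Z$, in a way that extends the first sheet. Let $V_2$ be the quasicompact complement of a smaller neighbourhood of $Z$. These data spread out over an \'etale neighbourhood of the point. After shrinking it, $\tau/\Nm(\beta)$ is so close to $1$ on $V_2$ that it has an $m$-th root there. Multiplying $\beta$ by this root, we get $\Nm(\beta)=\tau$ on $V_2$.

Over $V_2$ take the trivial line bundle with $\theta=\beta$. Over $V_1$ take the trivial line bundle on each sheet, with $\theta=(1,\dots,1,\tau)$. Over $V_1\cap V_2$ there is a unique isomorphism between the two that commutes with $\theta$ and is the identity on the first sheet. Gluing gives a line bundle on the whole cover, trivialized near $D$, for which $\theta$ is meromorphic along $D$. It is algebraic by GAGA \cite[II.2.7]{FS}.
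\end{proof}

\subsection{Unipotence}

\begin{proposition}\label{prop:unipotent}
For $S\to\cB$ and $g\in\cP(S)$, the endomorphism $g-1$ of $\cK_\st|_S$ is locally nilpotent. That is, inverting it gives zero.
\end{proposition}

\begin{proof}
We may assume $S=\Spa C$ is a geometric point, and we write $\cK$ for the stalk. The assertion can be tested on the groups $\Hom(c,\cK_\st)$ with $c$ compact. So it suffices to prove it for generators of $\cP(C)$.

\emph{Step 1: generators.} Call a closed point $x\in U$ good if $\widetilde{U}_{\mathrm{red}}\to U$ is \'etale over $x$. Almost all points are good. Given $g$, weak approximation provides a rational trivialization of the torsor that is regular at the bad points and is very close to the given one over $\BB$. So $g$ is a product of an element of $J_a(\BB)$ close to $1$ and of local modifications at good points.

Let $x$ be good, with completed local ring $B^+$, uniformizer $\xi$ and fraction field $B$. Over $B^+$ the cover $\widetilde U$ is a disjoint union of nilpotent thickenings of $\operatorname{Spec}B^+$. So $J_a(B)$ is generated by three kinds of elements: those of $J_a(B^+)$, which act trivially; unipotent elements; and elements $\nu(\xi)$, where $\nu$ is a cocharacter of $J_a$ over $B^+$.

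\emph{Step 2: exponentials.} The unipotent elements, and the elements of $J_a(\BB)$ close to $1$, have the form $\exp(v)$. Fix a closed point $y$ different from the points involved. The functions $z$ on the curve with at most a simple pole at $y$ are parametrized by $\BC(\cO(1))$, which is an open perfectoid disc. The family $\exp(zv)$ over this disc acts on $\cK_\st$, and contains both $1$ and $\exp(v)$. Since pullback to the disc is fully faithful, $\exp(v)$ acts as the identity.

\emph{Step 3: moving the auxiliary legs.} It remains to treat $g=\nu(\xi)$ at a good point $x$. On the untwisted stack, $\sh_V$ is defined for every position of its auxiliary leg in $\Div$, including the positions of the other legs. It thus gives a morphism
\[
\cK\to\cK\otimes R\Gamma(\Div,k)=\cK\oplus\cK[-1].
\]
The class of degree one comes from the degree map $W_F\to\Z$, so it vanishes at every geometric point of $\Div$. Hence $\sh_V\in\End(\cK)$ is independent of the position of the leg, and we compute it at $x$.

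\emph{Step 4: the affine Springer action.} For a parahoric subgroup $\mathbf{P}$ of the loop group $LG$ at $x$, define $\cK_{\mathbf{P}}$ in the same way as $\cK$, with an $\alpha$-stable lattice of type $\mathbf{P}$ at $x$. A kernel on $\mathbf{P}\backslash LG/\mathbf{Q}$ that has a right adjoint gives a map between $\cK_{\mathbf{P}}$ and $\cK_{\mathbf{Q}}$, by composing the unit, the rotation and the counit. This is the functoriality of traces; see \cite{LZ} and \cite[\S4]{HKW}. It is multiplicative in the kernel and additive in triangles. For $V$ irreducible, $\sh_V$ is the map attached to $\IC_V$ shifted into even degrees. The stalk of this kernel at $\xi^\mu$ has Euler characteristic $\dim V_\mu$.

Let $\mathbf{I}$ be an Iwahori subgroup. The extensions by zero of the constant sheaves on the double cosets define an action of $X_*(T)\rtimes\Omega$ on $\cK_{\mathbf{I}}$, as in \cite{Lus}. Write $t_\mu$ for the action of $\mu\in X_*(T)$. The two kernels between $L^+G$ and $\mathbf{I}$ give maps $p:\cK\to\cK_{\mathbf{I}}$ and $p':\cK_{\mathbf{I}}\to\cK$. Computing with Euler characteristics of stalks, we find
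\[
p'p=|\Omega|,\qquad pp'=\sum_{w\in\Omega}w,\qquad p\,\sh_V\,p'=\Big(\sum_\mu\dim V_\mu\,t_\mu\Big)\sum_{w\in\Omega}w .
\]
So $p$ is a split injection, and it intertwines $\sh_V$ with $\sum_\mu\dim V_\mu\,t_\mu$. It also commutes with $g$.

An $\alpha$-stable Iwahori lattice determines an element $t\in T$ over $a(x)$. This splits $\cK_{\mathbf{I}}$ into finitely many summands $\cK_{\mathbf{I},t}$. At $x$, the cocharacter $\iota\nu$ is central in the centralizer $G_{\alpha_s}$ of the semisimple part of $\alpha$. This is clear by equivariance if $\alpha=\alpha_s$. It follows in general because the unipotent variety of $G_{\alpha_s}$ is connected and conjugacy classes of cocharacters are discrete. Therefore $\iota\nu$ lies in the Iwahori subgroup of the lattice. Its image $\mu\in X_*(T)$ depends only on $t$, and
\begin{equation}\label{eq:roots}
\langle\gamma,\mu\rangle\neq0\ \Longrightarrow\ \gamma(t)\neq1\qquad\text{for every root }\gamma .
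\end{equation}

We claim that $g=t_\mu$ on $\cK_{\mathbf{I},t}$. A reduced expression of the translation by $\mu$ crosses only walls whose gradient $\gamma$ has $\langle\gamma,\mu\rangle\neq0$. By \eqref{eq:roots}, at each step $\alpha$ acts on the relevant $\mathbb{P}^1$ with two transversal fixed points. So the constant sheaf of $\mathbb{P}^1$ acts by the identity plus the exchange of these points, and the simple reflection acts by the exchange. Thus $t_\mu$ is induced by sending a stable lattice to the unique stable lattice in relative position $\mu$. The translate by $\iota\nu(\xi)$ is such a lattice. This proves the claim.

It follows that $\prod_\mu(g-t_\mu)=0$ on $\cK_{\mathbf{I}}$, where $\mu$ runs over a finite set that we may take stable under $\Omega\rtimes\Gamma$. So on $\cK$ the operator $g$ satisfies a monic polynomial with coefficients in $k[h_1,\dots,h_e]$, which reduces to a power of $g-1$ modulo $(h_1,\dots,h_e)$. The group $\Hom(c,\cK_\st)$ has a finite filtration by subquotients of local cohomology modules of the groups $\Hom(c,\cK[i])$. On these the $h_j$ are locally nilpotent. Hence so is $g-1$.
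\end{proof}

\subsection{Proof of Theorem~\ref{thm:BC}}

Take $S\to\cB$ with $\cP^\sigma(S)\neq\emptyset$, and write $P=\cP(S)$ and $P^\sigma=\cP^\sigma(S)$. Let $\Lambda$ be the localization of the group algebra $k[P\otimes\Q]$ at its augmentation ideal. We claim that over $S$ the map
\begin{equation}\label{eq:rational}
\cK_\st\to\cK_\st\otimes_{k[P]}\Lambda
\end{equation}
is an isomorphism. It is a filtered colimit of the analogous maps for finitely generated subgroups $P_1\subseteq P$ and $P_2\subseteq P\otimes\Q$, where $P_2$ contains the image of $P_1$ with finite index. The map from $k[P_1]$ to the localization of $k[P_2]$ is flat, and it is an isomorphism modulo each power of the augmentation ideal. By Proposition~\ref{prop:unipotent}, $\cK_\st$ is torsion for that ideal. The claim follows.

By Lemma~\ref{lem:twist} we have $\cK^\sigma_\st=\cK_\st\otimes_{k[P]}k[P^\sigma]$ over $S$. The map $\cT\mapsto\Nm(\cT)^{1/m}$ is a $P$-equivariant map $P^\sigma\to P\otimes\Q$. It induces a map $k[P^\sigma]\to\Lambda$ which sends a generator to a unit. So we obtain isomorphisms
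\[
\cK_\st\xrightarrow{\ \sim\ }\cK_\st\otimes_{k[P]}\Lambda\xleftarrow{\ \sim\ }\cK^\sigma_\st
\]
which involve no choices and are functorial in $S$. By Proposition~\ref{prop:sections} and v-descent, they glue to an isomorphism $\Psi:\cK_\st\to\cK^\sigma_\st$ on $\cB$. Locally it is given by
\[
\Psi=\Psi_\cT\circ\Nm(\cT)^{-1/m}.
\]
It is natural in $V$, and is compatible with fusion and with the $h_j$.

Now push forward to $Y$. We get an isomorphism between the restrictions to $Y$ of two complexes of ind-local systems on a power of $\Div_{\lE}$. The complement of $Y$ is a finite union of partial diagonals and their Galois translates. So, passing to $\ell$-adic realizations, the induced isomorphisms on cohomology extend over the complement (cf.\ \cite[VI.9.3]{FS}). They are therefore $W_{\lE}^I$-equivariant. The diagonals among the legs in $I$ lie in $Y$, so compatibility with fusion is retained.

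It remains to compare the partial Frobenius maps, and we may do so where the legs have distinct images. Moving the $i$-th leg to the next sheet and replacing $\varepsilon$ by $\theta\varepsilon$ there defines a bijection $\Phi_i$ between the torsors $\cP^\sigma$. By construction $\Psi_{\Phi_i\cT}=\Phi_i\Psi_\cT$. In the trivialization of the norm, the factor $\varepsilon$ is replaced by $\theta^m\varepsilon=\tau\varepsilon$. So $\Nm(\Phi_i\cT)=\tau_i\Nm(\cT)$, where $\tau_i\in\cP$ is the modification by $\tau$ at the $i$-th leg. This element acts as $s_i^N$. Hence
\[
\Phi_i\Psi=\Psi\,\tau_i^{1/m}=\Psi\,s_i^{1/n},
\]
where the roots are the unipotent ones. This is the required equivariance under $W_F^I$. \qed

\section{Parameters from a Levi subgroup}\label{sec:Levi}

The aim of this section is the following reduction.

\begin{proposition}\label{prop:Levi}
Let $G$ be quasisplit and $\phi$ regular. Let $M$ be the Levi subgroup dual to the centralizer of $A=S_\phi^0$, so that $\phi$ is a supercuspidal parameter of $M$. If $\cC_{M,\phi}\simeq D(k)$, then $\cC_\phi\simeq D(k)$.
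\end{proposition}

\subsection{A commutator relation}

In this subsection and the next two, $G$ is arbitrary. Let $\fg$ be the Lie algebra of $\D{G}_{der}$. We write $k(1)$ for the local system on $\Div$ in which Chern classes of line bundles on the leg take their values.

Let $\Delta$ be the diagonal of $\Div^2$. The line bundle $\cO(x_2)|_{x_1}$ has a section vanishing along $\Delta$. Its refined Chern class identifies $\Delta^!k(1)[2]$ with $k$, because evaluation at $x_1$ is a pro-\'etale $F$-torsor $\BC(\cO(1))\to\mathbb{A}^1$. So $k(1)[2]$ is the dualizing complex of $\Div$.

Let $c:\IC_{V}\to\IC_{V'}(1)[2]$ be a morphism on the local Hecke stack over $\Div$, and let $W\in\Rep(\LG)$. Convolving with $\IC_W$ at a second leg, in the two possible orders, gives two morphisms
\[
\IC_{V\boxtimes W}\to\IC_{V'\boxtimes W}(1)[2]
\]
over $\Div^2$. They are canonically equal away from $\Delta$. The Satake sheaves are universally locally acyclic over $\Div^2$, so $\Delta^!=\Delta^*(-1)[-2]$ on them. Hence the difference of the two morphisms is the Gysin image of a canonical morphism of representations
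\[
\{c,W\}:V\otimes W\to V'\otimes W .
\]

This operation is natural in $W$. It commutes with composing $c$ with morphisms of representations, and with convolving $c$ with an identity map at the first leg. It is a derivation in $W$, as one sees by passing $c$ through two factors one at a time. By Tannakian duality, it is therefore given by an invariant element of $\Hom(V,V')\otimes\operatorname{Lie}\D{G}$.

\begin{lemma}\label{lem:Casimir}
There is a morphism $\partial:\IC_\fg\to\IC_{\mathbf{1}}(1)[2]$ such that $\{\partial,W\}$ is the action map $\fg\otimes W\to W$ for every $W$.
\end{lemma}

\begin{proof}
Let $\mu$ be the sum of the positive coroots, and let $V$ be an extension to $\LG$ of the irreducible representation of highest weight $\mu$. On the open Schubert cell, the bundle has a canonical Borel reduction at the leg. The sum $\chi$ of the positive roots gives a line bundle there. Its Chern class is a morphism $\IC_V\to\IC_V(1)[2]$ over the open cell.

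Let $i$ be the inclusion of the boundary. Since the Satake category is semisimple, $i^*\IC_V$ lies in perverse degrees $\leq-2$ and $i^!\IC_V$ lies in perverse degrees $\geq2$. So $\Ext^j(i^*\IC_V,i^!\IC_V(1))=0$ for $j\leq3$. Hence the Chern class extends uniquely to a morphism $c$ on the whole Schubert variety.

The operation $\{c,-\}$ corresponds to an equivariant map $\omega:(\operatorname{Lie}\D{G})^*\to\End(V)$. Let $W$ have highest weight $\mu'$. We restrict to the modifications of torus bundles by $\mu$ at $x_1$ and $\mu'$ at $x_2$, working \'etale locally near the diagonal. These lie in the open cell for both orders of convolution. The two line bundles differ by $\cO(x_2)|_{x_1}$ raised to the power $\pm\langle\chi,\mu'\rangle$, with a fixed sign. So $\{c,W\}$ acts on the product of the highest weight vectors by $\pm\langle\chi,\mu'\rangle$.

This shows that $\omega$ vanishes on the central part and is nonzero on every simple factor. So it is injective on $\fg^*$. Choose an equivariant map $\fg\to V\otimes V^*$ that is dual to $\omega$ under the trace form. We take for $\partial$ the composite of this map, the convolution of $c$ with the identity of $V^*$, and the evaluation.
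\end{proof}

\subsection{The degree}

\begin{lemma}\label{lem:degree}
Let $\phi$ be regular. Every object $B$ of $\cC'$ has commuting endomorphisms $d_u(B)$, linear in $u\in\fa$ and natural in $B$, such that
\[
d_u(\cL_\mu B)=\cL_\mu(d_u(B))+\langle u,\mu\rangle .
\]
If $\pi$ is irreducible, the joint eigenvalues on the free module generated by $i_{b!}\pi$ form one $\pi_0S_\phi$-orbit in $\fa^*$.
\end{lemma}

\begin{proof}
For central $u$ we use the Kottwitz invariant, so we may replace $\fa$ by $\fa\cap\fg$. On $[A^\wedge/S_\phi]$, the Weil group acts trivially on the direct summand $\fa$ of $\fg$. We restrict $\partial$ to this summand and integrate over $\Div$. This gives a natural transformation $d:T_\fa\to\mathrm{id}$ on $\cC^\wedge$.

Now integrate the relation of Lemma~\ref{lem:Casimir} over the first leg. The Gysin map followed by this integration is the identity. With the sign of $\partial$ suitably chosen, we obtain
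\[
d(T_WB)-T_W(d(B))=\big(\text{the action }T_{\fa\otimes W}B\to T_WB\big).
\]
Each $T_\rho$ is a direct summand of some $T_W$, and all three terms preserve this summand by naturality. So the same relation holds for $T_\rho$.

On $\cC'$ we have $T_\fa B=\fa\otimes B$, and this defines $d_u(B)$ on the underlying object. Since $\fa$ acts trivially on $\cO(\pi_0S_\phi)$, the relation shows that $d_u(B)$ is a map of modules. By naturality the $d_u$ then commute. Applying the relation to $\rho=\Ind_A^{S_\phi}\mu$ gives the stated formula.

Finally, $\pi_0S_\phi$ acts on the endomorphism algebra of the free module generated by $i_{b!}\pi$, with invariants $\End(\pi)=k$. The map $u\mapsto d_u$ is equivariant. So invariant polynomials in the $d_u$ act by scalars.
\end{proof}

We call the joint eigenvalues the \emph{degrees} of a finite object of $\cC'$. For a finite object of $\cC^\wedge$, we mean the degrees of the free module it generates. In either category, objects with disjoint sets of degrees are orthogonal, and the finite objects decompose accordingly. This decomposition is given by central idempotents. So if a finite object of $\cC^\wedge$ has a single orbit of degrees, then each irreducible constituent of its stalks has the same orbit.

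\subsection{Supercuspidal representations}

\begin{lemma}\label{lem:exclusion}
If $\pi$ is supercuspidal and $\phi=\phi_\pi$ is regular, then $\phi$ is supercuspidal.
\end{lemma}

\begin{proof}
By (F2) we may assume $G$ is semisimple and simply connected. Then $\Bun_G$ has just one basic stratum. For a finite object $B$, let $\Theta_B$ be the character of its stalk on that stratum, restricted to the regular elliptic set.

The other strata contribute nothing to the Euler characteristic of $R\Hom(B,B')$, since their automorphism groups have noncompact centre. By \cite{SS}, this Euler characteristic is thus the elliptic pairing of $\Theta_B$ and $\Theta_{B'}$. Since the functors $T_\rho$ have adjoints, the representation ring of $S_\phi$ acts on the span of the $\Theta_B$ with $B\in\cC^\wedge$.

We use the character formula of \cite[\S6.5]{HKW}. Let $g$ be regular elliptic with centralizer $T_g$. For $\lambda\in X_*(T_g)$, let $g_\lambda$ be the stable conjugate of $g$ whose invariant is the image of $\lambda$ in $H^1(F,T_g)$. Up to replacing $V$ by its dual, the formula reads
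\[
\Theta_{T_VB}(g)=\sum_{\lambda}\dim V_\lambda\;\Theta_B(g_\lambda).
\]
So the representation ring of $\LG$ acts semisimply, through its values at finitely many points of $\D{G}$. The eigenspace for the identity element consists of the stable functions, as observed in \cite{Fu}.

The stable projection of $\Theta_\pi$ is nonzero. Indeed, the constant term of its local character expansion is a nonzero multiple of the formal degree \cite{HC}, and averaging over stable classes preserves the homogeneity of each term.

The representation ring of $S_\phi$ is finite over that of $\LG$. So the classes $\Theta_{T_\rho\pi}$ span a finite dimensional space. Its localization at the identity of $\D{G}$ is nonzero, and the only point of $S_\phi$ above the identity is $1$. Hence $\Theta_{T_\rho\pi}\neq0$ whenever $\rho\neq0$.

Suppose now that $A\neq1$. Take $\rho_j=\Ind_A^{S_\phi}(j\mu)$ with $\mu\neq0$. By Lemma~\ref{lem:degree}, the degrees of $T_{\rho_j}\pi$ go to infinity with $j$. So infinitely many of the classes $\Theta_{T_{\rho_j}\pi}$ are pairwise orthogonal. This is impossible in a finite dimensional space.
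\end{proof}

\subsection{Proof of Proposition~\ref{prop:Levi}}

Let $r=\dim A$. The roots of $G$ divide $X^*(A)\otimes\mathbb{R}$ into chambers, one for each parabolic subgroup with Levi factor $M$.

\emph{Step 1: the irreducible objects.} Suppose $i_{b!}\pi$ has parameter $\phi$. By (F2), the supercuspidal support of $\pi$ has a regular parameter. By Lemma~\ref{lem:exclusion} that parameter is supercuspidal. So $\pi$ is a constituent of a representation induced from some $M_{b'}(F)$, where $b'\in B(M)$ is basic, the inducing representation has parameter $\phi$, and $b'$ maps to $b$. We say that $i_{b!}\pi$ \emph{lies over} $\mu=\kappa(b')|_A$. The Newton point of $b$ is the dominant conjugate of $\mu$. By Lemma~\ref{lem:cuspidal} for $M$, the number of irreducible objects over a given $\mu$ is bounded independently of $\mu$.

\emph{Step 2: the deep strata.} For each closed chamber, choose finitely many generators $\mu'$ of its monoid of lattice points. Fix finitely many representations of $\LG$ that contain, as summands over $S_\phi$, the first three tensor powers of $\cO(\pi_0S_\phi)$ and their products with the $\Ind_A^{S_\phi}\mu'$. We call $\mu$ \emph{deep} if it is so far from the walls that (F3) applies to these representations.

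The torus $A$ acts trivially on $\cO(\pi_0S_\phi)$. So by (F3), this algebra preserves the union of the strata with a given deep Newton point, and acts there through Hecke operators of the Levi subgroup. The pullback of $[A^\wedge/A]\to\Par_G$ to the stack of parameters of that Levi subgroup is a disjoint union of copies of $[A^\wedge/A]$. They are indexed by the chambers of the given type.

Modules over a separable algebra can be formed in the homotopy category. So we may apply Lemma~\ref{lem:cuspidal} for $M$ to each copy. We obtain an object $B_\mu\in\cC'$ for each deep $\mu$, with these properties:
\begin{itemize}
\item $B_\mu$ generates a copy of the category of torsion complexes over $R$;
\item $\cL_{\mu'}B_\mu\cong B_{\mu+\mu'}$ for the chosen generators $\mu'$ of the chamber of $\mu$;
\item the free module on any irreducible object over a deep point is built from the $B_\mu$.
\end{itemize}
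By Lemma~\ref{lem:degree}, the degree of $B_\mu$ is $\mu$ plus a constant that depends only on the chamber.

\emph{Step 3: generation.} Fix a chamber, and let $B\in\cC'$ be a finite object with a single degree $\delta$. A Hecke operator moves Newton points by an amount at most linear in its highest weight. So for $|\mu|\leq t$, the constituents of $\cL_\mu B$ lie over points of norm $O(t)$. By Step 1, only $O(t^{r-1})$ irreducible objects in this range lie over points that are not deep. Each of them has at most $|\pi_0S_\phi|$ degrees.

The chamber contains a positive proportion of the lattice points of norm at most $t$. Hence we can choose $\mu$ arbitrarily far inside the chamber such that $\delta+\mu$ is not a degree of any of these objects. Then all constituents of $\cL_\mu B$ lie over deep points. Now $\cL_\mu B$ is a direct summand of the free module on its underlying object. So it lies in the subcategory generated by those $B_{\mu_1}$ that have degree $\delta+\mu$. By Step 2 there is at most one such $\mu_1$, and it lies in the fixed chamber.

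Thus the translates $\cL_\mu B_{\mu_0}$ of a single object $B_{\mu_0}$ generate $\cC'$. They are mutually orthogonal, because their degrees are distinct. Therefore $\cC'\simeq\QCoh([A^\wedge/A])$ as a module category, and $\cC_\phi\simeq D(k)$. \qed

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:fibre}}

We argue for all $F$ at once, by induction first on the absolute semisimple rank of $G$ and then on the order of $\phi(W_F)$. If $\phi$ is not supercuspidal, Proposition~\ref{prop:Levi} reduces us to a proper Levi subgroup. Its derived group is again simply connected. If $\phi(W_F)=1$, then $G$ is a split torus, and the theorem is local class field theory \cite[IX.6]{FS}. So we assume that $\phi$ is supercuspidal with nontrivial image.

We first note that $\phi_E$ is regular for every cyclic extension $E/F$. Indeed, $\Gal(E/F)$ acts on the Lie algebra of $S_{\phi_E}$, and its fixed vectors are central in $\operatorname{Lie}\D{G}$. So a generator has no nonzero fixed vector in the derived algebra. By \cite{BM}, a semisimple Lie algebra with such an automorphism is zero.

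The group $\phi(W_F)$ is solvable. So the extension cut out by $\phi$ contains a cyclic subextension $E/F$ of prime degree $n$. Let $\chi$ be a corresponding character of $F^\times$. Choose an unramified extension $F''/F$ containing all $N$-th roots of unity that lie in the maximal unramified extension of $F$. Let $F'/F''$ be unramified of degree $n$.

The character $\chi\circ\Nm_{F'/F}$ is trivial on $\mu_N(F')=\mu_N(F'')$. Hence it is the $N$-th power of a character of finite order. If $E\not\subseteq F'$, we can adjust this root by an unramified character so that it has order $nN$. Then $EF'/F'$ is liftable. The extension $F'/F$ is liftable because it is unramified.

By Corollary~\ref{cor:descent}, it suffices to prove the theorem for the regular parameter $\phi_{F'}$. If $\phi_{F'}$ is not supercuspidal, or if $E\subseteq F'$, the induction hypothesis gives this. Otherwise $\phi_{EF'}$ is regular and has smaller image. The theorem then holds for $\phi_{EF'}$, and a second application of Corollary~\ref{cor:descent} gives it for $\phi_{F'}$. \qed

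\subsection{Proof of Theorem~\ref{thm:size}}

After an unramified central twist, $\phi$ has finite image. By the proof of Lemma~\ref{lem:cuspidal}, the category $\cC^\wedge\otimes_Rk$ is semisimple, and its simple objects up to shift are the members of the packets $\Pi_\phi(G_b)$. It is a module over $\Rep(S_\phi)$, and it is graded by $\kappa(b)$ compatibly with the grading of $\Rep(S_\phi)$ by characters of $Z(\D{G})^\Gamma$. So it is induced from its neutral part, which is a module over $\Rep(\cS_\phi)$.

The de-equivariantization of the neutral part is $\cC_\phi$, which is $D(k)$ by Theorem~\ref{thm:fibre}. An action of the finite group $\cS_\phi$ on $D(k)$ is given by a class $c_\phi\in H^2(\cS_\phi,k^\times)$. Therefore $\cC^\wedge\otimes_Rk$ is the derived category of $c_\phi$-projective representations of $S_\phi$, with $\Rep(S_\phi)$ acting by tensor product. All the assertions follow. \qed

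\subsection{Proof of Theorem~\ref{thm:existence}}

Let $\phi$ be supercuspidal. Suppose first that $G$ is quasisplit and $b$ is basic. Choose a $z$-extension $G_1\to G$ with kernel $Z_1$, and a basic lift $b_1$ of $b$. Let $\phi_1$ be the image of $\phi$. By Theorem~\ref{thm:size} there is $\pi\in\Pi_{\phi_1}(G_{1,b_1})$. Its central character is trivial on $Z_1(F)$, so it is a representation of $G_b(F)$. Its parameter for $G_b$ has image $\phi_1$ by (F2). Since $Z_1$ is an induced torus, the map from parameters of $G$ to parameters of $G_1$ is injective. Hence $\pi\in\Pi_\phi(G_b)$.

For general $G$, choose $G\subseteq\lG$ with the same derived group and with $Z(\lG)$ connected. Then $\lG$ has the form $\lG^*_b$, with $\lG^*$ quasisplit and $b$ basic \cite[\S10]{Kot14}. By \cite{Lab}, $\phi$ lifts to a parameter $\tilde\phi$ of $\lG$, which is again supercuspidal. By the previous case $\Pi_{\tilde\phi}(\lG)$ is not empty. By (F2), the restriction to $G(F)$ of any member has its constituents in $\Pi_\phi(G)$. This proves (1).

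If $G$ is quasisplit, every parameter comes from a supercuspidal parameter of a Levi subgroup. So (2) follows from (1) by parabolic induction. \qed

\section{Lifting L-packets}\label{sec:lifting}

Let $G\subseteq\lG$ be quasisplit groups with the same derived group. Let $\phi$ be a supercuspidal parameter of $G$ and $\tilde\phi$ a lift to $\lG$, with central character $\tilde\chi$. Following \cite{Xu}, the \emph{coarse packet} $\widetilde{\Pi}_{\phi,\tilde\chi}$ consists of the irreducible representations of $\lG(F)$ with central character $\tilde\chi$ whose restriction to $G(F)$ meets $\Pi_\phi(G)$. Let $\mathfrak{X}$ be the group of characters of $\lG(F)/Z_{\lG}(F)G(F)$, and let $\alpha:\cS_\phi\to\mathfrak{X}$ be the homomorphism of \cite[\S3.2]{Xu}. By \cite[Lemma 3.3]{Xu}, its image is the stabilizer of $\tilde\phi$.

\begin{corollary}
The constituents of the restrictions of the members of $\Pi_{\tilde\phi}(\lG)$ are exactly the members of $\Pi_\phi(G)$. There is a decomposition into nonempty sets
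\[
\widetilde{\Pi}_{\phi,\tilde\chi}=\bigsqcup_{\omega\in\mathfrak{X}/\alpha(\cS_\phi)}\Pi_{\tilde\phi}(\lG)\otimes\omega .
\]
If the derived group is simply connected and $\cS_{\tilde\phi}=1$, then $\Pi_{\tilde\phi}(\lG)$ has a single member $\tilde\pi$, and $\tilde\pi\otimes\omega\cong\tilde\pi$ if and only if $\omega\in\alpha(\cS_\phi)$.
\end{corollary}

\begin{proof}
Every $\pi\in\Pi_\phi(G)$ occurs in the restriction of some irreducible $\tilde\pi$ \cite[Corollary 6.3]{Xu}. By (F2), the parameter of $\tilde\pi$ lifts $\phi$. So it is a twist of $\tilde\phi$ by a character of $\lG(F)/G(F)$, and this character lies in $\mathfrak{X}$ if $\tilde\pi$ has central character $\tilde\chi$. Twisting back gives the first assertion and shows that the sets cover the coarse packet. They are disjoint because their parameters are distinct, and they are nonempty by Theorem~\ref{thm:existence}. The last assertion follows from Theorem~\ref{thm:size}.
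\end{proof}

For supercuspidal parameters, this is the decomposition asked for in \cite[Conjecture 6.18(1)]{Xu}, with the Fargues--Scholze packets and with no hypothesis on $G$.

\end{document}
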